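\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf #1}}
\newcommand{\proofend}{\hfill$\Box$\par\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\detlb}{detlb}
\DeclareMathOperator{\vecdisc}{vecdisc}
\DeclareMathOperator{\hervecdisc}{hervecdisc}
\DeclareMathOperator{\tr}{tr}

\title{Tight gaps for the determinant and vector bounds for discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor and for all $m$ and $n$, how much the
hereditary discrepancy of $m$ sets on $n$ points can exceed the determinant
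lower bound. For $n\le m\le 2^n$ the largest ratio is of order
$\sqrt{\log m\cdot\log(2n/\log m)}$. We show that this ratio is attained even
if the determinant bound is replaced by the hereditary vector discrepancy. In
particular, $n$ sets on $n$ points can have discrepancy $\Omega(\log n)$ times
their hereditary vector discrepancy. This disproves a conjecture of
Matou\v{s}ek, and it shows that Bansal's rounding theorem is optimal for $m$
polynomial in $n$. We also prove that a union of $t$ systems of hereditary
discrepancy at most $D$ has hereditary discrepancy $O(\sqrt t\,D\log n)$,
regardless of the number of sets. For $t=2$, the case of S\'os's question,
this is best possible.
\end{abstract}

\section{Introduction}

For a real $m\times n$ matrix $A$, let $A[I,J]$ be the submatrix with rows $I$
and columns $J$, and let $A_J$ consist of the columns in
$J\subseteq[n]:=\{1,\ldots,n\}$. The \emph{discrepancy} and the
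\emph{hereditary discrepancy} of $A$ are
\[
\disc(A):=\min_{x\in\{-1,1\}^n}\|Ax\|_\infty,\qquad
\herdisc(A):=\max_{J\subseteq[n]}\disc(A_J),
\]
and its \emph{determinant lower bound} is
\[
\detlb(A):=\max_{k\ge1}\ \max_{|I|=|J|=k}|\det A[I,J]|^{1/k}.
\]
For a system $\FF$ of $m$ subsets of $[n]$, these parameters refer to the
incidence matrix. Throughout, $\log$ is the binary logarithm and $\|\cdot\|$
is the Euclidean norm. The letters $c,C,C_0,\ldots$ denote positive absolute
constants, and $c,C$ may change from line to line.

\begin{theorem}[Lov\'asz, Spencer, and Vesztergombi \cite{LSV}]
Every real matrix $A$ satisfies $\herdisc(A)\ge\frac12\detlb(A)$.
\end{theorem}

The ratio $\herdisc/\detlb$ is unbounded by an example of Hoffman, and a
construction of P\'alv\"olgyi \cite{Pal} makes it $\Omega(\log n)$; see
\cite{Mat} for both. Matou\v{s}ek \cite{Mat} proved that it is always
$O(\log(mn)\sqrt{\log n})$, and Jiang and Reis \cite{JR} improved this to
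$O(\sqrt{\log m\log n})$. Li and Nikolov \cite{LN} showed that the latter bound
is tight for $n\le m\le 2^{n^{1-\varepsilon}}$, with $\varepsilon>0$ fixed.
They also proved an upper bound of $O(\sqrt n)$ for all $m$.

Here we find the order of the largest ratio in the whole range. Put
\[
\nu:=\min(m,n),\qquad \ell:=\min(\nu,\log 2m),\qquad
\Phi(m,n):=\sqrt{\ell\log(2\nu/\ell)}.
\]
Thus, for $m,n\ge2$, the order of $\Phi(m,n)$ is
\[
\log m\ \text{ if } m\le n,\qquad
\sqrt{\log m\cdot\log\frac{2n}{\log m}}\ \text{ if } n\le m\le 2^n,\qquad
\sqrt n\ \text{ if } m\ge 2^n.
\]

\begin{theorem}\label{t:main}
Every real $m\times n$ matrix $A$ satisfies
\[
\herdisc(A)\le 72\,\Phi(m,n)\cdot\detlb(A).
\]
For all $m,n\ge1$ this is optimal up to the constant factor, even for
matrices with entries in $\{0,1\}$.
\end{theorem}

The inequality is asymptotically stronger than both earlier bounds whenever
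$\log m$ is $n^{1-o(1)}$ and $o(n)$. For instance, for $m=2^{n/\log n}$ they
give $O(\sqrt n)$, while the truth is of order $\sqrt{n\log\log n/\log n}$.

We turn to unions. S\'os asked how $\herdisc(\FF_1\cup\FF_2)$ is related to
$\herdisc(\FF_1)$ and $\herdisc(\FF_2)$; see \cite{LSV}. Matou\v{s}ek
\cite{Mat} bounded the hereditary discrepancy of a union of $t$ systems, each
of hereditary discrepancy at most $D$, by way of determinants. With the
improvement in \cite{JR}, this gives $O(D\sqrt{t\log m\log n})$. A version for
systems with unequal discrepancies, with a factor $O(\log^{3/2}m)$, is in
\cite{MNT}. By Theorem~\ref{t:main}, the dependence on $m$ cannot be removed
from the determinant bound. It can, however, be removed for unions.

\begin{theorem}\label{t:union}
If $\FF_1,\ldots,\FF_t$ are set systems on $[n]$, then
\[
\herdisc(\FF_1\cup\cdots\cup\FF_t)\le
C\log(2n)\biggl(\sum_{r=1}^t\herdisc(\FF_r)^2\biggr)^{1/2}.
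\]
The same holds for real matrices with $n$ columns stacked on top of each other.
\end{theorem}

P\'alv\"olgyi's example is a union of two systems of hereditary discrepancy $1$,
so the factor $\log n$ is necessary already for $t=2$. The square root is
necessary too, as one sees by splitting a Hadamard matrix into single rows. We
do not know whether $\sqrt t$ and $\log n$ have to appear as a product when $t$
grows.

\heading{Vector discrepancy and Matou\v{s}ek's conjecture. }
The \emph{vector discrepancy} $\vecdisc(A)$ is the minimum of
$\max_i\|\sum_j a_{ij}u_j\|$ over all unit vectors $u_1,\ldots,u_n\in\R^n$, and
$\hervecdisc(A):=\max_J\vecdisc(A_J)$. The argument of \cite{Mat} rests on a
theorem of Bansal \cite{Ban}, according to which
\begin{equation}\label{e:bansal}
\herdisc(\FF)=O(\log(mn))\cdot\hervecdisc(\FF).
\end{equation}
Matou\v{s}ek conjectured that $\log(mn)$ can be replaced by $\sqrt{\log(mn)}$
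here. Whether (\ref{e:bansal}) is tight is also recorded as an open problem in
\cite{LN}. The conjecture turns out to be false.

\begin{theorem}\label{t:vec}
For all $m,n\ge1$ there is a system $\FF$ of at most $m$ sets on at most $n$
points such that
\[
\disc(\FF)\ge c\,\Phi(m,n)\cdot\hervecdisc(\FF)>0.
\]
\end{theorem}

For $m=n$ the factor is $\Omega(\log n)$, which matches (\ref{e:bansal}). The
following lemma ties Theorems~\ref{t:main} and~\ref{t:vec} together.

\begin{lemma}\label{l:detvec}
Every real matrix $A$ satisfies $\detlb(A)\le16\hervecdisc(A)$.
\end{lemma}

Theorem~\ref{t:vec} and Lemma~\ref{l:detvec} give the optimality claimed in
Theorem~\ref{t:main}.\footnote{For $\detlb$ alone, optimality can also be
obtained by adjusting the parameters in the examples of \cite{LN}. Those
examples do not contradict Matou\v{s}ek's conjecture.}
Conversely, the inequality in Theorem~\ref{t:main} and Lemma~\ref{l:detvec}
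show that Theorem~\ref{t:vec} is optimal. So the largest values of
$\herdisc/\detlb$ and of $\herdisc/\hervecdisc$ are both $\Theta(\Phi(m,n))$.

\section{Two facts about vector discrepancy}

The first fact is the semidefinite dual of vector discrepancy. We will need it
in Section~\ref{s:example}.

\begin{lemma}[{\cite[Lemma~6]{Mat}}]\label{l:dual}
Let $\FF=\{F_1,\ldots,F_m\}$ be a set system on $[n]$ with $\vecdisc(\FF)\ge D$.
Then there are $w_1,\ldots,w_m\ge0$ with $\sum_iw_i\le1$ and real
$z_1,\ldots,z_n$ with $\sum_jz_j\ge D^2$ such that
\begin{equation}\label{e:dual}
\sum_{i=1}^m w_i\biggl(\sum_{j\in F_i}x_j\biggr)^2\ge\sum_{j=1}^nz_jx_j^2
\qquad\text{for all }x\in\R^n.
\end{equation}
\end{lemma}

The second fact is Lemma~\ref{l:detvec}. We deduce it from restricted
invertibility, which was applied to vector discrepancy by Nikolov and Talwar
\cite{NT}. In the form due to Spielman and Srivastava \cite{SS}, it says that
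for a nonzero $k\times k$ matrix $P$ and $\varepsilon\in(0,1)$ there is a set
$S\subseteq[k]$ with $|S|\ge\lfloor\varepsilon^2\|P\|_F^2/\|P\|^2\rfloor$ such
that $\|Px\|^2\ge(1-\varepsilon)^2\|P\|_F^2\|x\|^2/k$ for all $x$ supported on
$S$. Here $\|P\|_F$ is the Frobenius norm and $\|P\|$ is the operator norm.

\heading{Proof of Lemma~\ref{l:detvec}. }
Let $D:=\hervecdisc(A)$, let $B$ be a $k\times k$ submatrix of $A$, and let
$\lambda_1\ge\cdots\ge\lambda_k$ be the eigenvalues of $B^TB$. Fix $j$, and let
$P$ be the orthogonal projection on the span of the first $j$ eigenvectors.
There is a set $S$ with $|S|\ge j/8$ such that every $x$ supported on $S$
satisfies
\[
\|Bx\|^2\ge\lambda_j\|Px\|^2\ge\frac{j\lambda_j}{4k}\|x\|^2.
\]
For $j\ge4$ this is restricted invertibility with $\varepsilon=\frac12$. For
$j\le3$ we take a single index $l$ with $P_{ll}\ge j/k$.

Let $(u_l)_{l\in S}$ be unit vectors witnessing $\vecdisc(B_S)\le D$. We apply
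the last inequality to each coordinate of these vectors and add the results:
\[
kD^2\ge\frac{j\lambda_j}{4k}\sum_{l\in S}\|u_l\|^2\ge\frac{j^2\lambda_j}{32k}.
\]
Hence $(\det B)^2=\prod_j\lambda_j\le(32D^2)^k(k^k/k!)^2\le(32e^2D^2)^k$, and
$32e^2<16^2$.
\proofend

\heading{Remark. } Apart from the constant, the proof uses only that
$\sum_{l\in S}\|u_l\|^2\ge|S|/2$. So $\detlb$ is also at most a constant times
the hereditary \emph{partial} vector discrepancy of \cite{JR}. The opposite
inequality is proved there, and this one is stated as a conjecture.

\section{Proof of Theorem~\ref{t:main}}

It remains to prove the inequality. We use Bansal's random walk, essentially
in the version of Jiang and Reis \cite{JR}. The gain comes from a different
analysis of its last stage. Once only about $\log m$ coordinates are moving,
we control all rows by a single ellipsoid instead of by a union bound.

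Let $a_1,\ldots,a_m$ be the rows of $A$, and put $\delta:=\detlb(A)$ and
$\sigma:=2e\delta$. We may assume $\delta>0$. The next lemma is a variant of
one in \cite{JR}; the eigenvalue argument is close to Larsen's \cite{Lar}.

\begin{lemma}\label{l:cov}
For every nonempty $S\subseteq[n]$ there is a symmetric matrix $X$, vanishing
outside $S\times S$, such that $0\preceq X\preceq I$, $\tr X\ge|S|/2$, and
$a_i^TXa_i\le\sigma^2$ for all $i$.
\end{lemma}

\heading{Proof. }
We restrict all vectors to $S$ and write $s:=|S|$, $k:=\lceil s/2\rceil$. The
matrices with $0\preceq X\preceq I$ and $\tr X\ge s/2$ form a compact convex
set. By the minimax theorem, it suffices to find, for each probability vector
$w$, one such $X$ with $\tr(MX)\le\sigma^2$, where $M:=\sum_iw_ia_ia_i^T$.

Let $\lambda_1\ge\cdots\ge\lambda_s\ge0$ be the eigenvalues of $M$. Their $k$th
elementary symmetric function is the sum of the principal $k\times k$ minors
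of $M$. So the Binet--Cauchy formula gives
\[
\lambda_k^k\le\sum_{J\subseteq S,\,|J|=k}\ \sum_{|I|=k}(\det A[I,J])^2
\prod_{i\in I}w_i\le\binom sk\frac{\delta^{2k}}{k!}
\le\Bigl(\frac{e^2s\delta^2}{k^2}\Bigr)^k.
\]
Thus $\lambda_k\le\sigma^2/s$, and we let $X$ be the orthogonal projection on
the span of the eigenvectors for $\lambda_k,\ldots,\lambda_s$.
\proofend

We also use a theorem of Kiefer and Wolfowitz \cite{KW}, in the following
form. For every $S\subseteq[n]$ there is a probability vector $w$ such that
\begin{equation}\label{e:kw}
\max_i\,(a_i^Ty)^2\le|S|\sum_iw_i(a_i^Ty)^2\qquad\text{for all $y$ supported on }S.
\end{equation}

\heading{The walk. }
Fix $J\subseteq[n]$; we will bound $\disc(A_J)$. All vectors below are supported
on $J$. We start at a vertex $x_0$ of the polytope $\{x\in[-1,1]^J:Ax=0\}$. At
most $\nu$ of its coordinates in $J$ differ from $\pm1$.

Call $j\in J$ \emph{alive} at a point $x$ if $|x_j|<1-1/n$. As long as the set
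$S$ of coordinates alive at $x_\tau$ is nonempty, we put
\[
x_{\tau+1}:=x_\tau+\gamma X^{1/2}\xi,\qquad\gamma:=n^{-3/2},
\]
where $X$ is given by Lemma~\ref{l:cov} for $S$ and $\xi\in\{-1,1\}^n$ is a fresh
uniformly random vector. A step has length at most $1/n$ and changes only alive
coordinates. So the walk is a martingale that stays in the cube.

For $p=\lceil\log\nu\rceil,\ldots,1,0$, let \emph{phase} $p$ consist of the
steps taken with $2^{p-1}<|S|\le2^p$, and let $T_p$ be their number. Condition on
the history up to the start of a nonempty phase $p$, and let $S_p$ be the alive
set at that moment. The sum $\sum_{j\in S_p}x_j^2$ lies in $[0,2^p]$, and each
step of the phase increases it by $\gamma^2\tr X\ge\gamma^22^{p-2}$ in
expectation. Therefore
\begin{equation}\label{e:time}
\gamma^2\,\E\,T_p\le4,
\end{equation}
both conditionally and unconditionally. In particular, the walk ends almost
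surely.

\heading{Early phases. }
Consider the phases with $p>\lceil\log\ell\rceil$. If there are any, then
$\ell=\log2m$. There are at most $\log(2\nu/\ell)$ of them, so their total length
$T$ satisfies $\gamma^2\E\,T\le4\log(2\nu/\ell)$.

Since $\E\,e^{u^T\xi}\le e^{\|u\|^2/2}$, for every $\theta>0$ the process
\[
e^{-\theta^2\sigma^2\gamma^2\tau/2}\sum_{i=1}^m
\bigl(e^{\theta a_i^Tx_\tau}+e^{-\theta a_i^Tx_\tau}\bigr)
\]
is a nonnegative supermartingale with initial value $2m$. Optional stopping at
$T$ and Jensen's inequality yield
$\theta\,\E\|Ax_T\|_\infty-\frac12\theta^2\sigma^2\gamma^2\E\,T\le\ln2m$.
With the best choice of $\theta$, we get
\[
\E\|Ax_T\|_\infty\le2\sigma\sqrt{2\ln(2m)\log(2\nu/\ell)}\le3\sigma\Phi(m,n).
\]
If there are no early phases, then $T=0$ and $Ax_T=0$.

\heading{Late phases. }
Let $\Delta_p$ be the displacement of the walk during phase $p$, and condition
on the start of the phase again. Martingale increments are orthogonal, so
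(\ref{e:time}) gives $\E(a_i^T\Delta_p)^2\le4\sigma^2$ for every $i$. The vector
$\Delta_p$ is supported on $S_p$, and so (\ref{e:kw}) implies
$\E\|A\Delta_p\|_\infty^2\le4\sigma^22^p$. Consequently,
\[
\sum_{p\le\lceil\log\ell\rceil}\E\|A\Delta_p\|_\infty
\le\frac{2\sigma\sqrt{2\ell}}{1-2^{-1/2}}\le10\sigma\Phi(m,n).
\]

Hence some run of the walk ends at a point $x$ with
$\|Ax\|_\infty\le13\sigma\Phi(m,n)$. We round each $x_j$, $j\in J$, to a nearest
sign. This changes it by at most $1/n$, and the entries of $A$ are at most
$\delta$ in absolute value. So
$\disc(A_J)\le(26e\,\Phi(m,n)+1)\delta\le72\,\Phi(m,n)\delta$.
\proofend

\section{Proof of Theorem~\ref{t:union}}

We replace determinants by Gaussian measure, which behaves well under
intersections. Let $g$ denote a standard Gaussian vector in $\R^s$.

\begin{lemma}\label{l:ball}
If $B$ is a real matrix with $s$ columns and $\herdisc(B)\le D$, then for all
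$\lambda>0$,
\[
\Pr[\|Bg\|_\infty\le\lambda]\ge\exp(-C_0sD^2/\lambda^2).
\]
\end{lemma}

For $\lambda$ of order $D$, which is all that is needed for bounded $t$, a bound
of this kind is implicit in the work of Dadush, Nikolov, Talwar, and
Tomczak-Jaegermann \cite{DNTT}. We need the decay in $\lambda$. The passage from
covering numbers to Gaussian measure below is the method of Kuelbs and Li
\cite{KL}.

Let $N(K,K')$ be the least number of translates of $K'$ that cover $K$, and let
$U$ be the Euclidean unit ball. A class $H$ of real functions
\emph{$\tau$-shatters} a set $J$ if there is a function $b$ on $J$ such that,
for every $J'\subseteq J$, some $f\in H$ has $f\ge b+\tau$ on $J'$ and $f\le b$
on $J\setminus J'$. Let $v(H,\tau)$ be the largest size of such a $J$. We use
three known results.
\begin{enumerate}
\item[(a)] (Rudelson and Vershynin \cite[Theorem~1.3]{RV}) Suppose that
$v(H,4\tau)\le\frac12v(H,\tau)$ for all $\tau>0$. Then for every finitely
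supported probability measure $\mu$, each subset of $H$ that is
$\tau$-separated in $L_2(\mu)$ has at most $\exp(Cv(H,c\tau))$ elements.
\item[(b)] (Dudley \cite{Dud}) For compact $L\subset\R^s$ we have
$\E\max_{f\in L}f^Tg\le C\int_0^\infty\sqrt{\ln N(L,uU)}\,du$.
\item[(c)] (Artstein, Milman, and Szarek \cite{AMS}) For a symmetric convex
body $L$ with polar $L^\circ$ and for $\rho>0$, we have
$\ln N(U,\rho L^\circ)\le C\ln N(L,c\rho U)$.
\end{enumerate}

\heading{Proof of Lemma~\ref{l:ball}. }
We may assume $D=1$ and $B\ne0$. Let $L\subset\R^s$ be the convex hull of the rows
of $B$ and their negatives, regarded as a class of functions on $[s]$.

Suppose that $L$ $\tau$-shatters $J$. Then for every $x\in\{-1,1\}^J$ there are
$f,f'\in L$ with $(f_j-f'_j)x_j\ge\tau$ for all $j\in J$, and so
$\tau|J|\le2\|B_Jx\|_\infty$. Thus $v(L,\tau)\le\lfloor2/\tau\rfloor$.

To meet the hypothesis of (a), we add infinitely many new coordinates and
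consider $H:=L\times\prod_{j\ge1}[0,2/j]$. Then
$v(H,\tau)=v(L,\tau)+\lfloor2/\tau\rfloor$ lies between $\lfloor2/\tau\rfloor$
and $2\lfloor2/\tau\rfloor$, so (a) applies to $H$. With $\mu$ uniform on $[s]$,
we obtain
\begin{equation}\label{e:entropy}
\ln N(L,\rho U)\le C\sqrt s/\rho\qquad\text{for all }\rho>0.
\end{equation}
From now on we work in the linear span of $L$, and we replace $g$ by its
projection on this space. There $K:=L^\circ=\{x:\|Bx\|_\infty\le1\}$.

Let $k\ge1$ be real, $\rho:=\sqrt s/k$, and $L_\rho:=L\cap\rho U$. By (b) and
(\ref{e:entropy}),
\begin{equation}\label{e:width}
\E\max_{f\in L_\rho}f^Tg\le C\int_0^\rho(\sqrt s/u)^{1/2}\,du=2C\sqrt{s/k}.
\end{equation}
Put $\lambda:=C_1\sqrt{s/k}$ with $C_1$ large. By Markov's inequality, with
probability at least $\frac12$ the vector $g$ lies in
$\frac\lambda2L_\rho^\circ\subseteq\frac\lambda2(K+\rho^{-1}U)$. By (c) and
(\ref{e:entropy}), $e^{Ck}$ translates of $K$ cover $\rho^{-1}U$. Hence $e^{Ck}$
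translates of $\lambda K$ cover $\frac\lambda2(K+\rho^{-1}U)$. By Anderson's
inequality \cite{And}, no translate of a symmetric convex set has larger
Gaussian measure than the set itself. So
$\Pr[g\in\lambda K]\ge\frac12e^{-Ck}$, which proves the lemma for
$\lambda\le C_1\sqrt s$.

For larger $\lambda$, note that the entries of $B$ are at most $1$ in absolute
value, so $L\subseteq\sqrt s\,U$. Then (\ref{e:width}) with $k=1$ gives
$\E\|Bg\|_\infty\le C\sqrt s$. The function $x\mapsto\|Bx\|_\infty$ is
$\sqrt s$-Lipschitz, so $\|Bg\|_\infty$ has variance at most $s$, and
$\E\|Bg\|_\infty^2\le C_2s$. We may assume $C_1^2\ge2C_2$. For
$\lambda>C_1\sqrt s$ we then have
$\Pr[\|Bg\|_\infty\le\lambda]\ge1-C_2s/\lambda^2\ge\exp(-2C_2s/\lambda^2)$.
\proofend

\heading{Proof of Theorem~\ref{t:union}. }
Let $A$ be obtained by stacking matrices with hereditary discrepancies
$D_1,\ldots,D_t$, not all zero, and put $\lambda^2:=20C_0\sum_rD_r^2$. Let
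$S\subseteq[n]$ have size $s\ge1$, and let
$K:=\{x\in\R^S:\|A_Sx\|_\infty\le\lambda\}$. Royen's correlation inequality
\cite{Roy} states that the Gaussian measure of an intersection of closed
symmetric convex sets is at least the product of their measures. Together with
Lemma~\ref{l:ball}, it shows that $K$ has measure at least $e^{-s/20}$.

We finish by the pigeonhole argument of Giannopoulos \cite{Gia}. Since $K$ is
symmetric, each translate $x+K$ with $x\in\{-1,1\}^S$ has measure at least
$e^{-s/2}e^{-s/20}$. As $2^se^{-0.55s}>e^{s/10}$, some point lies in more than
$e^{s/10}$ of these translates. A Hamming ball of radius $s/50$ has at most
$e^{s/10}$ points. So there are $x,x'$ differing in more than $s/50$
coordinates such that $x+K$ meets $x'+K$.

Now $(x-x')/2$ lies in $K\cap\{-1,0,1\}^S$, and it colors more than $s/50$
elements of $S$. We repeat with the uncolored elements. After $O(\log2n)$
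rounds everything is colored, and each round contributes at most $\lambda$ to
the discrepancy.
\proofend

\section{The example}\label{s:example}

Here we prove Theorem~\ref{t:vec}. The ground set will be the set of leaves of
a ternary tree. Every subtree has an odd number of leaves, so a $\pm1$ coloring
is unbalanced on all subtrees at all levels. On the other hand, three unit
vectors can add up to zero, so a vector coloring can balance all subtrees
except the leaves. We will take unions of random subtrees. The main task is to
show that the advantage of vectors survives in every restriction.

For a coloring $\chi$ and a set $G$, write $\chi(G):=\sum_{j\in G}\chi(j)$.

\begin{lemma}\label{l:base}
For every sufficiently large integer $h$ there is a sequence
$\GG=(G_1,\ldots,G_p)$ of $p=100\cdot9^h$ subsets of a set $V$ of size $9^h$ such
that
\begin{enumerate}
\item[\rm(i)] $\frac1p\sum_{i=1}^p|\chi(G_i)|\ge h/64$ for every
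$\chi\colon V\to\{-1,1\}$, and
\item[\rm(ii)] $\hervecdisc(\GG)\le14\sqrt h$.
\end{enumerate}
\end{lemma}

\heading{Proof. }
Let $V$ be the set of leaves of the complete ternary tree of depth $2h$, ordered
from left to right. We identify a node $I$ with the interval of leaves below
it, and put $\mu(I):=|I|/|V|$. So $\mu(I)=3^{-d}$ for a node of depth $d$.

We form a random set $G$ as follows. Each node $I$ of depth greater than $h$ is
\emph{selected} independently with probability $h\mu(I)$, and $G$ is the union
of the selected nodes. Let $G_1,\ldots,G_p$ be independent copies of $G$. We show
that each of (i) and (ii) holds with probability tending to $1$ as
$h\to\infty$.

\heading{Property (i). }
We make the selection in two rounds. First each node $I$ of depth greater than
$h$ becomes a \emph{candidate} with probability $2h\mu(I)$, and then each
candidate is selected with probability $\frac12$. The number of candidates has
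mean $2h^2$ and variance at most $2h^2$. The expected number of nested pairs of
candidates is at most $2h^2\cdot2h\sum_{d>h}3^{-d}=2h^33^{-h}$. So with
probability at least $\frac12$, the candidates $I_1,\ldots,I_r$ are pairwise
disjoint and $r\ge h^2$.

Fix such candidates and a coloring $\chi$. Then $\chi(G)$ is the sum of a
uniformly random subfamily of the numbers $\chi(I_1),\ldots,\chi(I_r)$. These
are odd, and hence nonzero. By the Erd\H{o}s--Littlewood--Offord inequality
\cite{Erd}, the sum takes any given value with probability at most
$\binom r{\lfloor r/2\rfloor}2^{-r}\le r^{-1/2}\le1/h$. There are at most $h/2$
integers in $[-h/8,h/8]$. Altogether, $\Pr[|\chi(G)|>h/8]\ge\frac14$.

By Hoeffding's inequality, the probability that $|\chi(G_i)|>h/8$ holds for
fewer than $p/8$ indices $i$ is at most $e^{-p/32}\le e^{-3|V|}$. A union bound
over the $2^{|V|}$ colorings gives (i).

\heading{Light families of pairs. }
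A set \emph{separates} a pair of leaves if it contains exactly one of them. For
a family $Q$ of pairs, let $c_I$ be the number of pairs in $Q$ separated by the
node $I$. We call $Q$ \emph{light} if
\[
c_I\le2\ \text{ for all nodes }I,\qquad\text{and}\qquad\sum_Ic_I\,\mu(I)\le3.
\]
A subfamily of a light family is light. We need two claims.

\medskip\noindent
\emph{Claim 1. For every $J\subseteq V$ with $|J|\ge2$ there are two light
families, each consisting of disjoint pairs of elements of $J$, that together
cover $J$.}

\smallskip
For $u\in J$, let $I_u$ be the largest node with $I_u\cap J=\{u\}$. The nodes
$I_u$ are pairwise disjoint, so $\sum_u\mu(I_u)\le1$. The parent of $I_u$ is an
interval containing another element of $J$. Hence it contains an element $u'$
that immediately precedes or follows $u$ in $J$. The nodes separating
$\{u,u'\}$ lie strictly below this parent, on the paths to $u$ and to $u'$.
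Their total measure is thus at most
$2\mu(I_u)(1+\frac13+\frac19+\cdots)=3\mu(I_u)$.

An interval separates at most two pairs of consecutive elements of $J$.
Therefore the family $\{\{u,u'\}:u\in J\}$ is light. As a graph it is a union of
disjoint paths, so it splits into two matchings. This proves Claim~1.

\medskip
For $R\subseteq[p]$, let $Y(R,Q)$ be the number of $(i,e)\in R\times Q$ such that
$G_i$ separates $e$.

\medskip\noindent
\emph{Claim 2. With probability tending to $1$, we have
$Y(R,Q)\le12h(|R|+|Q|)$ for all $R\subseteq[p]$ and all light $Q$.}

\smallskip
Fix $R$ and a light $Q$, with $|R|=a\ge1$ and $|Q|=b\ge1$. If $G_i$ separates
$e$, then some node selected for $G_i$ separates $e$. So
$Y(R,Q)\le\sum_{i\in R}\sum_Ic_I\xi_{iI}$, where $\xi_{iI}$ is the indicator of
$I$ being selected for $G_i$. These indicators are independent, and
$2^{c_I}-1\le\frac32c_I$. Thus
\[
\E\,2^{Y(R,Q)}\le\exp\Bigl(ah\sum_I\mu(I)(2^{c_I}-1)\Bigr)\le e^{4.5ah}\le2^{7ah},
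\]
and the inequality fails for $(R,Q)$ with probability at most $2^{-5ah-12bh}$.
For large $h$, there are at most $p^a|V|^{2b}\le2^{4ah+7bh}$ choices of $(R,Q)$
with these sizes. Since $\sum_{a,b\ge1}2^{-ah-5bh}\to0$, Claim~2 follows.

\heading{Property (ii). }
Assume the conclusion of Claim~2, and let $D$ be the vector discrepancy of some
restriction of $\GG$. Take $w$ and $z$ from Lemma~\ref{l:dual} for this
restriction, and let $J:=\{j:z_j>0\}$, so that $D^2\le\sum_{j\in J}z_j$. If
$|J|\le1$, then (\ref{e:dual}) immediately gives $D^2\le1$. Otherwise, let $Q$ be
one of the two families from Claim~1.

Let $Z$ be the $p\times|Q|$ matrix whose entry for $i\in[p]$ and
$e=\{u<v\}\in Q$ is $\mathbf 1_{G_i}(u)-\mathbf 1_{G_i}(v)$. Let $W$ be the
diagonal matrix with entries $w_i$, and let $\Lambda$ be the diagonal matrix
with entries $z_u+z_v$, $\{u,v\}\in Q$. Given $y\in\R^Q$, we apply
(\ref{e:dual}) with $x_u=y_e$ and $x_v=-y_e$ for each $e=\{u<v\}\in Q$, and with
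$x$ zero elsewhere. This is possible because the pairs are disjoint, and it
gives $Z^TWZ\succeq\Lambda$.

The matrix $M:=W^{1/2}Z\Lambda^{1/2}$ therefore satisfies
$M^TM\succeq\Lambda^2$. So the sum $\|M\|_*$ of its singular values satisfies
\begin{equation}\label{e:nuc}
\|M\|_*\ge\tr\Lambda.
\end{equation}

We bound $\|M\|_*$ from above by factorization, as in \cite{NT,MNT}. Consider
the bipartite graph on $[p]$ and $Q$ whose edges are the nonzero entries of $Z$.
By Claim~2, each of its nonempty subgraphs has a vertex of degree at most
$d:=24h$. We delete such vertices one at a time and assign every edge to the
endpoint deleted first. This yields $Z=Z'+Z''$, where both matrices have entries
in $\{0,\pm1\}$, each row of $Z'$ has at most $d$ nonzero entries, and each
column of $Z''$ has at most $d$ nonzero entries.

Using the triangle inequality, the inequality
$\|M_1M_2\|_*\le\|M_1\|_F\|M_2\|_F$, and $\tr W\le1$, we get
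\[
\|M\|_*\le\|W^{1/2}Z'\|_F\,\|\Lambda^{1/2}\|_F+
\|W^{1/2}\|_F\,\|Z''\Lambda^{1/2}\|_F\le2\sqrt{d\tr\Lambda}.
\]
Together with (\ref{e:nuc}), this shows $\tr\Lambda\le4d$. The two families
cover $J$, so $D^2\le\sum_{j\in J}z_j\le8d=192h$, and (ii) follows.
\proofend

So far the ratio of the two discrepancies is of order $\sqrt h$. The remaining
factor comes from a product with the power set, an amplification step due to
Li and Nikolov \cite{LN}.

\heading{Proof of Theorem~\ref{t:vec}. }
Let $\GG$ be as in Lemma~\ref{l:base}, let $N\ge1$, and consider the system
\[
\FF:=\{T\times G_i:\ T\subseteq[N],\ i\in[p]\}
\]
on $[N]\times V$. Given a restriction of $\FF$, we color each of the $N$ layers
$\{a\}\times V$ by vectors according to (ii), using mutually orthogonal
subspaces for different layers. This shows $\hervecdisc(\FF)\le14\sqrt{Nh}$.

Now let $\chi$ be a $\pm1$ coloring of $[N]\times V$, with layers
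$\chi_1,\ldots,\chi_N$. By (i), some $i$ satisfies
$\sum_a|\chi_a(G_i)|\ge Nh/64$. Let $T$ be either the set of $a$ with
$\chi_a(G_i)>0$ or its complement, whichever contributes more to this sum. Then
$|\chi(T\times G_i)|\ge Nh/128$. Hence
\[
\disc(\FF)\ge c\sqrt{Nh}\cdot\hervecdisc(\FF)>0.
\]

It remains to choose the parameters. Suppose first that $\nu/\ell\ge C_3$ for a
sufficiently large constant $C_3$. Then $\ell=\log2m$ and $m$ is large. We put
$N:=\lfloor\ell/4\rfloor$, and we let $h$ be the largest integer with
$9^h\le\sqrt{\nu/\ell}$; it is large enough for Lemma~\ref{l:base}. The system
$\FF$ has $N9^h\le\nu\le n$ points and at most
$100\,(2m)^{1/4}\sqrt m\le m$ sets. Moreover,
$Nh\ge c\,\ell\log(2\nu/\ell)=c\,\Phi(m,n)^2$, as required.

If $\nu/\ell<C_3$, then $\Phi(m,n)=O(\sqrt\ell)$. In this case we take all
nonempty subsets of $[N]$, where $N:=\max(1,\lfloor\ell\rfloor-1)\ge\ell/3$.
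This system has at most $m$ sets and at most $n$ points. Its discrepancy is at
least $N/2$, while orthonormal vectors show that its hereditary vector
discrepancy is at most $\sqrt N$.
\proofend

\end{document}
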